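\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{claim}{Claim}
\DeclareMathOperator{\lcm}{lcm}
\setenumerate[0]{label=(\roman*), ref=\roman*}

\begin{document}
\title{On two-colorings of the integers without long progressions\\ of small common difference}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cohen asked how slowly the length of the longest monochromatic arithmetic progression with common difference $d$ can grow in a two-coloring of the integers. We construct a coloring in which this length is $O(\log d/\log\log d)$. Hence the logarithmic bound proved by Beck in 1980 does not give the right order of growth.
\end{abstract}

\section{Introduction}

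Throughout, $[n]=\{1,\ldots,n\}$, logarithms are to base $2$, and $x \bmod M$ is the least nonnegative residue. A $k$-AP is an arithmetic progression of integers with $k$ terms.

For a coloring $\chi:\mathbb{Z}\to\{0,1\}$ and a positive integer $d$, let $\ell_\chi(d)$ be the supremum of the lengths of the monochromatic progressions with common difference $d$. Van der Waerden's theorem says that $\ell_\chi$ is unbounded. Cohen asked how slowly it can grow: for which functions $F$ does every two-coloring satisfy $\ell_\chi(d)\geq F(d)$ for infinitely many $d$? The question was publicized by Erd\H{o}s \cite{Er,EG} and is Problem 187 in Bloom's collection \cite{Bloom}.

Cohen's question is tied to the van der Waerden number $w(k;r)$, the least $N$ for which all $r$-colorings of $[N]$ have a monochromatic $k$-AP. If $\ell_\chi(d)<k$ for all $d<N$, then $w(k;2)>N$. So one coloring with slowly growing $\ell_\chi$ bounds $w(k;2)$ from below for all $k$ at once. We know of no implication in the other direction. A coloring of $[N]$ with no monochromatic $k$-AP may be constant on $k-1$ consecutive integers, so a limit of such colorings may be constant.

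Erd\H{o}s found a coloring with $\ell_\chi(d)=O(d)$, and Petruska and Szemer\'edi obtained $O(\sqrt d)$ (see \cite{EG}). In 1980, Beck \cite{Beck} used the Lov\'asz local lemma to obtain $\ell_\chi(d)\leq(1+o(1))\log d$. To our knowledge, this bound has not been improved since. We show that logarithmic growth can be avoided.

\begin{thm}\label{thm1}
There are a constant $C$ and a two-coloring $\chi$ of the integers such that, for every $d\geq3$,
\[\ell_\chi(d)\leq \frac{C\log d}{\log\log d}.\]
\end{thm}

Fox and Hunter \cite{FH} recently proved that $w(k;3)$ is super-exponential in $k$, and a subsequent preprint of OpenAI \cite{OAI} proves $w(k;2)>k^{ck}$ for some $c>0$ and all large $k$. Theorem \ref{thm1} strengthens the latter result, as it achieves such a bound for all large $k$ with a single coloring. It does not determine the optimal function in Cohen's question. The lower bounds we know come from upper bounds on $w(k;2)$ and are much smaller.

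\section{Proof of Theorem \ref{thm1}}

Our argument resembles the one that Fox and Schildkraut \cite{FS}, improving on Alon and Zaks \cite{AZ}, used for sequences with bounded gaps. They make their random choices on whole blocks of integers. The structure built into the blocks rules out, for every outcome, the progressions that meet too few blocks, and the local lemma handles the rest. Our blocks are the sets of integers with a common \emph{label}, which records coarse information about their digits. The structure inside the blocks comes from reversing the color on a sparse family of spheres, as in Behrend's construction \cite{Behrend}.

Three ingredients of the construction at a single scale are, to our knowledge, due to \cite{OAI}: correcting a balanced coloring by rare reversals on spheres, using cells that shrink near the carries, and using an auxiliary modulus divisible by all small integers. The new difficulty is that infinitely many scales share two colors, so the reversals made for one scale could undo the work of another. Claim \ref{approx} overcomes this. No result of \cite{FS} or \cite{OAI} is assumed.

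We use the following form of the local lemma (see \cite{AlSp}).

\begin{lem}[Lov\'asz local lemma]\label{lll}
Consider finitely many events, each determined by a subset of a family of independent random variables. For an event $B$, let $\Gamma(B)$ consist of the other events that share a variable with $B$. Suppose that there are numbers $z_B\in[0,1)$ with
\[\mathbb{P}(B)\leq z_B\prod_{B'\in\Gamma(B)}(1-z_{B'})\qquad\text{for every }B.\]
Then some outcome avoids all of the events.
\end{lem}

We also need to count the ways in which a progression can pass through a periodic partition.

\begin{lem}\label{count}
Let $k\geq2$ and $M,R,\lambda\geq1$ be integers, and partition $\{0,\ldots,M-1\}$ into at most $R$ intervals. Put
\[f(x)=\big(\text{the interval containing }x\bmod M,\ \lfloor x/M\rfloor \bmod\lambda\big).\]
The \emph{shape} of a $k$-AP $(x_j)_{j=0}^{k-1}$ is the sequence $(f(x_j))_j$, up to adding a constant modulo $\lambda$ to all second coordinates. There are at most $k^4R^2\lambda$ shapes, and at most $k^7R^2$ of them have two equal terms.
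\end{lem}

\begin{proof}
Write $x_j=M(a+jz)+\alpha+j\beta$ with integers $a,z$ and $0\leq\alpha,\beta<M$. Extended periodically, the partition cuts $[0,kM)$ into at most $kR$ intervals. Consider the at most $k^2R$ lines $\alpha+j\beta=u-1/2$, where $0\leq j<k$ and $u$ is a left endpoint of one of these intervals. They divide the $(\alpha,\beta)$-plane into at most $k^4R^2$ regions. The region determines all first coordinates and all carries $c_j=\lfloor(\alpha+j\beta)/M\rfloor$, and then $z\bmod\lambda$ determines the shape. If $f(x_j)=f(x_{j+b})$ with $b\geq1$, then $bz\equiv c_j-c_{j+b}\pmod\lambda$. For each of the at most $k^2$ pairs $(j,b)$, this has at most $b\leq k$ solutions $z$ modulo $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $A=10^6$, and let $t_0$ be a sufficiently large integer. Implicit constants do not depend on $t_0$ unless they refer to the final bound on $\ell_\chi$. For each \emph{scale} $t\geq t_0$, put
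\[n_t=2^t,\qquad K_t=n_t^5,\qquad H_t=n_t^{25},\qquad q_t=2^{tn_t^4},\qquad Q_t=q_t^{n_t}=2^{tK_t}.\]
Let $U_{t_0}=1$ and $U_{t+1}=U_tQ_t$, so that
\begin{equation}\label{size}
2^{tK_t}\leq U_{t+1}\leq2^{2tK_t}.
\end{equation}
For $x\in\mathbb{Z}$, let $X_t(x)=\lfloor x/U_t\rfloor$ and $D_t(x)=X_t(x)\bmod Q_t$. Let $y_t(x)\in\mathbb{Z}^{n_t}$ be the vector of digits of $D_t(x)$ in base $q_t$.

For $i\in[n_t]$, partition $\{0,\ldots,q_t^i-1\}$ into intervals, called \emph{cells}, as follows. Cut the lower half from left to right into intervals $\{u,\ldots,u+\lfloor u/H_t\rfloor\}$, truncating the last one, and reflect to get the upper half. There are at most $2(2+H_t\log Q_t)\leq n_t^{31}$ cells, and any $u,u'$ in the same cell satisfy
\begin{equation}\label{cell}
|u-u'|\leq\min(u,\,q_t^i-1-u)/H_t.
\end{equation}
The \emph{$(t,i)$-cell} of $x$ is the cell containing $X_t(x)\bmod q_t^i$. Put
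\[\lambda_{t,i}=\lcm(1,\ldots,n_t^2)\ \text{ for }i<n_t,\qquad \lambda_{t,n_t}=\Lambda_t=\lcm(1,\ldots,A^2K_t),\]
and recall the elementary bounds $2^{a-1}\leq\lcm(1,\ldots,a)\leq4^a$. The \emph{$(t,i)$-label} of $x$ consists of its $(t,i)$-cell and the residue $\lfloor X_t(x)/q_t^i\rfloor\bmod\lambda_{t,i}$. It is a function of the kind considered in Lemma \ref{count}, with $M=U_tq_t^i$. The \emph{label} $L(x)$ is the list of the $(t,i)$-labels of $x$ for all $t$ and $i$.

The \emph{key} $\kappa_t(x)$ consists of the $(t,i)$-cells of $x$ for $i\in[n_t]$, the residue $X_t(x)\bmod H_t$, and the squared Euclidean norm $|y_t(x)|^2$. Since $H_t$ divides $Q_t$, the key is determined by $D_t(x)$. We will choose a bit $\eta_t(\kappa)$ for each scale $t$ and key $\kappa$, and then a bit $\xi(L)$ for each label $L$. With addition modulo $2$, the coloring is
\[\chi(x)=\xi(L(x))+\phi(x),\qquad\text{where}\qquad\phi(x)=\sum_{t\geq t_0}\eta_t(\kappa_t(x)).\]
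We say that $x$ is \emph{reversed at scale $t$} if $\eta_t(\kappa_t(x))=1$.

Let $s\geq s_0=8t_0$. A progression has \emph{rank $s$} if it has $A^3K_s$ terms, its common difference is at least $U_{s-1}$, and $X_{s+1}$ is constant on it. It suffices to ensure that no progression of any rank is monochromatic. Indeed, suppose that $U_{s-1}\leq d<U_s$. On a progression with difference $d$ and $2A^3K_s$ terms, $X_{s+1}$ takes at most two values, so the progression contains one of rank $s$. Hence $\ell_\chi(d)<2A^3K_s$. By (\ref{size}), we have $\log d\geq(s-2)K_{s-2}$ and $\log\log d\leq6s$, so $\ell_\chi(d)=O(\log d/\log\log d)$. For the finitely many $d<U_{s_0-1}$, passing to every $U_{s_0-1}$-th term shows that $\ell_\chi(d)$ is finite.

When discussing a progression $P=(x_j)_{j=0}^{k-1}$ of rank $s$, we write $d$ for its common difference and
\[n=n_s,\qquad k=A^3n^5,\qquad h=\lceil n^{3/2}\rceil.\]
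The $(t,i)$-labels and keys with $t>s$ are constant on $P$. Since $s$ is large,
\begin{equation}\label{fine}
10k\leq H_t\leq\Lambda_t\qquad\text{for all }t\geq s/4-1.
\end{equation}
Let $b=b(P)$ be the least positive integer such that $L(x_j)=L(x_{j+b})$ for some $j$, with $b=k$ if the labels are distinct. Let $m=m(P)=\max(h,\lfloor b/8\rfloor)$, and note that $b<9m$. We call $P$ \emph{clustered} if its $m$ most frequent labels cover more than half of its terms, and \emph{spread} otherwise. Ties in frequency are always broken by first occurrence. A label occurs at most $2k/b$ times on $P$, so a clustered progression has $m>b/4$. It therefore has $m=h$ and $b<4h$.

The \emph{profile} of $P$ is the list of its shapes for the $(t,i)$-labels with $t\leq s$. There are fewer than $2n$ such pairs $(t,i)$. By Lemma \ref{count}, the number of profiles of rank $s$ is at most
\begin{equation}\label{profiles}
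2^{O(sn)}\ \text{ with }b<k,\qquad\text{and}\qquad 2^{O(n^3)}\prod_{t\leq s}4^{A^2K_t}\leq e^{2k/A}\ \text{ with }b=k.
\end{equation}
The profile determines which terms of $P$ have equal labels. Together with the label of one specified term, it determines all of the labels.

We now record how $D_t$ and the keys behave along a progression.

\begin{claim}
Suppose that $D_t$ takes $\nu$ values on a $k$-AP $P$, where $k\leq H_t$ is arbitrary.
\begin{enumerate}
\item Each of these values is taken at most $6k/\nu$ times.
\item On the terms of $P$ with a given key $\kappa_t$, the function $D_t$ takes at most two values.
\end{enumerate}
\end{claim}

\begin{proof}
Suppose that a value is taken at the indices $j_1<\cdots<j_\mu$. Each $(j_a-j_1)d$ is congruent modulo $U_{t+1}$ to an integer of absolute value less than $U_t$. Extend $P$ to $2k$ terms. If $j<k$ and $D_t(x_j)=v$, then at each of the $\mu$ indices $j+j_a-j_1$ the value of $D_t$ is $v-1$, $v$ or $v+1$ modulo $Q_t$. An index is counted in this way for at most three values $v$, so $\mu\nu\leq6k$. This proves (i).

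For (ii), suppose that three terms $x-cd$, $x$ and $x+ad$, with $a,c\geq1$, have the same key. For a function $g$, write $\Delta g=ag(x-cd)+cg(x+ad)-(a+c)g(x)$. Rounding errors give $|\Delta X_t|<a+c<H_t$, while equality of the keys shows that $H_t$ divides $\Delta X_t$. So $\Delta X_t=0$. Let $u_i=X_t\bmod q_t^i$. Then $q_t^i$ divides $\Delta u_i$, and $|\Delta u_i|<q_t^i$ by (\ref{cell}), so $\Delta u_i=0$. The coordinates of $y_t$ are $(u_i-u_{i-1})/q_t^{i-1}$, where $u_0=0$, and hence $\Delta y_t=0$. The three vectors have the same norm, so they are equal by strict convexity.
\end{proof}

\begin{claim}
Let $P$ have rank $s$, and let $s/4<t\leq s$.
\begin{enumerate}
\setcounter{enumi}{2}
\item If $b\leq A^2K_t$, then $D_t$ takes either at most two values or $k$ distinct values on $P$.
\item If $b\leq n_t^2$, then $P$ can be cut into at most two runs of consecutive terms, on each of which $X_t(x_j)$ and $y_t(x_j)$ are affine functions of $j$.
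\end{enumerate}
\end{claim}

\begin{proof}
In both cases $b<k$, so $P$ has terms $x$ and $x'=x+bd$ with the same label. Let
\[r=(x'\bmod U_t)-(x\bmod U_t),\qquad r'=(x'\bmod U_{t+1})-(x\bmod U_{t+1}).\]
Comparing the $(t-1,n_{t-1})$-labels and the $(t,n_t)$-labels, and using (\ref{cell}) and (\ref{fine}), we obtain
\begin{align}
bd&\equiv r\pmod{\Lambda_{t-1}U_t},&|r|&\leq U_t/H_{t-1}\leq U_t/(10k),\label{low}\\
bd&\equiv r'\pmod{\Lambda_tU_{t+1}},&|r'|&\leq U_{t+1}/H_t\leq U_{t+1}/(10k).\label{high}
\end{align}

In (iii), $b$ divides $\Lambda_t$. By (\ref{high}), $\delta=r'/b$ is an integer and $d\equiv\delta\pmod{U_{t+1}}$. If $|\delta|\geq U_t$, then $U_t\leq|j\delta|\leq U_{t+1}/10$ for $0<j<k$, so the values of $D_t$ on $P$ are distinct. If $|\delta|<U_t$, then $|r'-r|<(k+1)U_t\leq\Lambda_{t-1}U_t$. Since $\Lambda_{t-1}$ divides $\Lambda_t$, the two congruences force $r'=r$. Thus $k|\delta|<U_t$, and $D_t$ takes at most two values.

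In (iv), $b$ divides $\Lambda_{t-1}$ and every $\lambda_{t,i}$. By (\ref{low}), we have $d=zU_t+r/b$ for an integer $z$, and $X_t(x')-X_t(x)=bz$. Every term of $P$ is $x+jd$ for some $|j|<k$, and
\[X_t(x+jd)=X_t(x)+jz+e_j,\qquad\text{where}\qquad e_j=\left\lfloor\frac{(x\bmod U_t)+jr/b}{U_t}\right\rfloor.\]
The sequence $e_j$ is monotone, lies in $\{-1,0,1\}$, and takes at most two values on $P$. Cut $P$ where it changes. Then $X_t$ is affine on each run.

Now fix $i\in[n_t]$, and let $u$ and $u'$ be the residues of $X_t(x)$ and $X_t(x')$ modulo $q_t^i$. Equality of the $(t,i)$-labels gives $bz\equiv u'-u\pmod{\lambda_{t,i}q_t^i}$. So $\delta_i=(u'-u)/b$ is an integer, and
\[X_t(x+jd)\equiv u+j\delta_i+e_j\pmod{q_t^i}.\]
If $\delta_i=0$, this residue is constant on each run. Otherwise $|j\delta_i+e_j|\leq k|\delta_i|\leq\min(u,q_t^i-1-u)$ by (\ref{cell}), so the right side is already the least nonnegative residue. In both cases $X_t\bmod q_t^i$ is affine on each run. As this holds for every $i$, the vector $y_t$ is affine there too.
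\end{proof}

\noindent {\bf Reversals.} We next fix the bits $\eta_t(\kappa)$. They will rule out the clustered progressions whatever $\xi$ turns out to be.

\begin{claim}
The bits $\eta_t(\kappa)$ can be chosen so that each integer is reversed at only finitely many scales and the following hold.
\begin{enumerate}
\setcounter{enumi}{4}
\item For every $t$ and every $k\leq H_t$, a $k$-AP on which $D_t$ takes $\nu$ values has at most $k(240K_t/\nu+36\cdot2^{-t/4})$ terms that are reversed at scale $t$.
\item For every choice of $\xi$, no clustered progression is monochromatic.
\end{enumerate}
\end{claim}

\begin{proof}
Choose the bits independently, with $\eta_t(\kappa)=1$ with probability $p_t=2^{-t/2}$. Since $\sum_tp_t$ converges, almost surely every integer is reversed at only finitely many scales.

Consider a progression as in (v), and let $a=\lceil20K_t+3\nu2^{-t/4}\rceil$. At most $\nu$ keys occur on it, and the probability that at least $a$ of them receive the bit $1$ is at most
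\[(e\nu p_t/a)^a\leq2^{-ta/4}\leq2^{-5tK_t}.\]
If fewer than $a$ do, then the bound in (v) holds, because each key covers at most $12k/\nu$ terms by (i) and (ii). The values of $D_t$ along a progression are determined by its length and by its first term and difference modulo $U_{t+1}$. By (\ref{size}), there are at most $H_t2^{4tK_t}$ possibilities. So (v) fails at scale $t$ with probability at most $2^{-t}$.

For (vi), define the \emph{record} of a clustered progression $P$ of rank $s$ to be its profile together with its sequences of keys at the scales $t\leq s$. We count the records. By (\ref{profiles}), there are $2^{O(sn)}$ profiles. The keys at the scales $t<4s/5$ are determined by $x_0$ and $d$ modulo $U_{\lceil4s/5\rceil}$, which leaves at most $2^{4sn^4}$ possibilities. For $4s/5\leq t\leq s$, the cells are determined by the profile, and Lemma \ref{count} allows at most $k^4H_t^2$ sequences of residues $X_t\bmod H_t$. For these $t$ we have $b<4h\leq n_t^2$, so by (iv), $|y_t(x_j)|^2$ is a polynomial in $j$ of degree at most two on each of at most two runs. It is determined by the cut and at most three values on each run, which leaves at most $k(n_tq_t^2)^6=2^{O(tn_t^4)}$ possibilities. Altogether there are $2^{O(sn^4)}$ records.

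Fix a record, and let $J$ be the set of indices covered by the $h$ most frequent labels. One of the runs given by (iv) for $t=s$ contains more than $k/4$ indices of $J$. If $X_s$ is nonconstant on this run, then $D_s$ is injective on it, since $X_s$ is affine and $X_{s+1}$ is constant. If $X_s$ is constant on it, then $D_{s-1}$ is injective on it, since $d\geq U_{s-1}$. By (ii), there is therefore a scale $\tau\in\{s-1,s\}$ at which at least $k/8$ different keys occur on $J$.

If a progression with this record is monochromatic for some $\xi$, then $\sum_{t\leq s}\eta_t(\kappa_t(x_j))$ modulo $2$ depends only on $L(x_j)$. Its restriction to $J$ is then one of at most $2^h$ functions, and the record determines this list of functions. After conditioning on the bits at all scales other than $\tau$, each function prescribes at least $k/8$ bits at scale $\tau$. It thus arises with probability at most $(1-p_\tau)^{k/8}\leq\exp(-n^{9/2})$. So (vi) fails at rank $s$ with probability at most
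\[2^{O(sn^4)}\cdot2^h\cdot\exp(-n^{9/2})\leq2^{-s}.\]
The failure probabilities over all scales and ranks sum to less than $1$.
\end{proof}

From now on, $\phi$ is fixed. Along a spread progression, a single scale may reverse many terms. The next claim shows that the combined effect of all scales is nevertheless close to one of a small number of patterns.

\begin{claim}\label{approx}
For each $s\geq s_0$ and integer $m\geq h$, there is a family $\Psi(s,m)\subseteq\{0,1\}^k$ of size at most $e^{m/400}$ with the following property. If $P$ has rank $s$, $m(P)=m$ and $c\in\{0,1\}$, then the sequence $(\phi(x_j)+c)_j$ differs from some $\psi\in\Psi(s,m)$ in fewer than $k/12$ places.
\end{claim}

\begin{proof}
For $s/4<t\leq s$, let $\nu_t$ be the number of values of $D_t$ on $P$, and put
\[\theta_t=\begin{cases}\sqrt{K_tm}&\text{if }A^2K_t<9m,\\ 2&\text{if }A^2K_t\geq9m.\end{cases}\]
Obtain $\psi$ from $(\phi(x_j)+c)_j$ by omitting from the sum defining $\phi$ those scales $s/4<t\leq s$ with $\nu_t>\theta_t$. Let $\Psi(s,m)$ be the family of all sequences obtained in this way. Since $K_{t+1}=32K_t$, we have
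\begin{equation}\label{geom}
\sum_{t:\,A^2K_t<9m}\sqrt{K_t/m}\leq4/A.
\end{equation}

An omitted scale with $A^2K_t<9m$ has $K_t/\nu_t\leq\sqrt{K_t/m}$. An omitted scale with $A^2K_t\geq9m$ has $b\leq A^2K_t$, and hence $\nu_t=k$ by (iii). By (v), (\ref{fine}) and (\ref{geom}), the number of places that change is at most
\[k\left(\frac{960}{A}+\frac{480K_s}{k}+36\sum_{t>s/4}2^{-t/4}\right)<\frac{k}{12}.\]

It remains to count the possible $\psi$. The scales $t>s$ and the constant $c$ together contribute a constant sequence. The contribution of the scales $t\leq s/4$ is determined by $x_0$ and $d$ modulo $U_{\lfloor s/4\rfloor+1}$, so it has at most $2^{sn^{5/4}}$ possibilities by (\ref{size}). For $s/4<t\leq s$, Lemma \ref{count} with $M=U_t$, $R=1$ and $\lambda=Q_t$ shows that $D_t$ partitions the indices in one of at most $k^7+1$ ways. Given the partition, the contribution of scale $t$ to $\psi$ has at most $2^{\theta_t}$ possibilities. By (\ref{geom}), we have $\sum_t\theta_t\leq4m/A+2s$. Since $m\geq n^{3/2}$,
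\[|\Psi(s,m)|\leq2\cdot2^{sn^{5/4}}(k^7+1)^s\,2^{4m/A+2s}\leq e^{m/400}.\qedhere\]
\end{proof}

\noindent {\bf Probabilities.} Choose the bits $\xi(L)$ independently and uniformly. Let $P$ be a spread progression of rank $s$, let $m=m(P)$, and let $\psi\in\Psi(s,m)$. List the labels on $P$ in decreasing order of frequency and divide the list into consecutive groups of $m$, discarding an incomplete last group. Give each label a \emph{target}, the more frequent value of $\psi_j$ among the indices $j$ with that label (or $0$ in case of a tie). A group together with its targets is a \emph{test} of size $m$. We regard two tests as the same if they have the same labels and targets.

For a test $T$ of size $m$, let $B_T$ be the event that $\xi$ differs from the target on fewer than $m/3$ of its labels. Hoeffding's inequality gives $\mathbb{P}(B_T)\leq e^{-m/18}$.

If no $B_T$ occurs, then no spread progression $P$ is monochromatic. To see this, let $\mu_1\geq\mu_2\geq\cdots$ be the frequencies of the labels on $P$, padded with zeros. For every $\psi\in\Psi(s,m)$, the number of $j$ with $\xi(L(x_j))\neq\psi_j$ is at least
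\[\sum_{g\geq1}\frac m3\cdot\frac{\mu_{gm}}2\geq\frac16\sum_{i>m}\mu_i\geq\frac{k}{12}.\]
If all terms of $P$ had color $c$, then $\xi(L(x_j))=\phi(x_j)+c$ for every $j$, contradicting Claim \ref{approx}.

\vspace{2mm}

\noindent {\bf Dependencies.} We bound the number of tests of size $m$ that contain a given label. Such a test is determined by the rank $s$, an index at which the label occurs, the profile, and $\psi$. Since $m\geq n^{3/2}$, there are at most $\log m$ choices of $s$, and then at most $k\leq A^3m^4$ choices of the index. By (\ref{profiles}), there are $2^{O(sn)}$ profiles with $b<k$. Profiles with $b=k$ arise only when $m=k/8$, and then there are at most $e^{16m/A}$ of them. So there are at most $e^{m/400}$ profiles in all. The number of tests is therefore at most
\[(\log m)\cdot A^3m^4\cdot e^{m/400}\cdot e^{m/400}\leq e^{m/100},\]
where we use that every test has size at least $2^{s_0}$.

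\vspace{2mm}

\noindent {\bf Choice of parameters.} For a test $T$ of size $m$, let $z_T=e^{-m/30}$. For every label $L$, the preceding count gives
\begin{equation}\label{load}
\sum_{T\ni L}z_T\leq\sum_{m\geq2^{s_0}}e^{m/100-m/30}\leq\frac1{100}.
\end{equation}

\vspace{2mm}

\noindent {\bf Checking the conditions.} Take any finite family of tests, and let $T$ be a member of size $m$. By (\ref{load}), the sum of $z_{T'}$ over the tests $T'$ that share a label with $T$ is at most $m/50$. Each $z_{T'}$ is less than $1/2$, so $1-z_{T'}\geq e^{-2z_{T'}}$. Taking the product over these tests,
\[z_T\prod_{T'}(1-z_{T'})\geq e^{-m/30}\exp\Big(-2\sum_{L\in T}\sum_{T'\ni L}z_{T'}\Big)\geq e^{-m/30-m/50}\geq e^{-m/18}\geq\mathbb{P}(B_T).\]
By Lemma \ref{lll}, any finitely many of the events $B_T$ can be avoided. Each of them depends on finitely many bits, so by compactness some $\xi$ avoids them all. For this $\xi$, no spread progression is monochromatic, and by (vi) no clustered progression is either. This proves the theorem.
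\end{proof}

\noindent {\bf AI usage:} The arguments and text of this paper were produced by an AI system.

\end{document}
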